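\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Finite presentability of $\I(N_g)$]
{Finite presentability of the Torelli group of a non-orientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Torelli group $\I(S)$ of a compact surface $S$ is the kernel of the
action of its mapping class group on $H_1(S;\Z)$. When $S$ is closed and
non-orientable, Hirose and Kobayashi found a normal generating set for
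$\I(S)$. We prove that the Torelli group of a compact non-orientable
surface of genus $g$ is finitely presented for $g\geq19$, and more
generally that it is of type $F_k$ for $g\geq6k+7$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We write $N_g^b$ (resp.\ $\Sigma_g^b$) for the compact connected
non-orientable (resp.\ orientable) surface of genus $g$ with $b$ boundary
components, and omit $b$ when it is $0$. The \emph{mapping class group}
$\M(S)$ consists of the isotopy classes of diffeomorphisms of $S$ that fix
$\partial S$ pointwise and, if $S$ is orientable, preserve the orientation.
The \emph{Torelli group} $\I(S)$ is the kernel of its action on
$H_1(S;\Z)$. A group is \emph{of type $F_k$} if it has a classifying space
with finite $k$-skeleton. Thus $F_1$ means finitely generated and $F_2$
means finitely presented.

In the orientable case, Powell~\cite{po} found generators for
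$\I(\Sigma_g)$, and Johnson~\cite{j} proved that finitely many suffice when
$g\geq3$. Recently Gaifullin~\cite{ga} proved that
$H_k(\I(\Sigma_g);\Z)$ is finitely generated for $k\leq g-2$. For
automorphism groups of free groups, Ershov~\cite{e} studied finite
presentability of some partial Torelli subgroups.

In the non-orientable case, the action of $\M(N_g)$ on homology was
determined by McCarthy--Pinkall~\cite{mp} and Gadgil--Pancholi~\cite{gp}.
Hirose and Kobayashi~\cite{hk} obtained a normal generating set for
$\I(N_g)$ when $g\geq4$. For $g\geq5$, their theorem says that $\I(N_g)$ is
generated by the Dehn twists about curves cutting off $N_2^1$ (BSCC maps)
and the bounding pair maps cutting off $\Sigma_1^2$ (BP maps), the other
side being non-orientable in both cases. Kobayashi~\cite{ko} extended this
to $\I(N_g^b)$. These generating sets are infinite, and finite generation
was left as a question in \cite{hk}. Our main result gives, in large genus,
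finiteness of the relations and of all higher syzygies as well as of the
generators.

\begin{thm}\label{thm}
Let $k\geq1$, $g\geq6k+7$ and $b\geq0$. Then $\I(N_g^b)$ is of type $F_k$.
In particular, $\I(N_g^b)$ is finitely presented for $g\geq19$.
\end{thm}

Together with the theorem of Hirose and Kobayashi, this gives the following.

\begin{cor}
For $g\geq19$, the group $\I(N_g)$ has a finite presentation whose
generators are BSCC maps and BP maps of the two kinds above.
\end{cor}

We do not claim that the bound $6k+7$ is optimal. The proof does not decide
finite presentability for $4\leq g\leq18$, and it does not produce explicit
relators.

The proof is an induction on $k$, and has three parts. First, we reduce the
problem to a property of one transvection at a time, which we call
tameness. Combining a statement about one transvection with bounded
generation is the strategy of Gaifullin~\cite{ga} for homology. In our
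setting the linear group acts only up to errors, and we control these with
a theorem of van der Kallen~\cite{vdk}. Second, we prove a finiteness
statement for the groups that push a boundary component around a surface.
This uses the method of Bieri--Neumann--Strebel and Bieri--Renz
\cite{bns,br}, in a topological form close to \cite{fgs}. As in
\cite{eh,cep}, an arithmetic group is used to move a character into general
position. Third, we write a power of a transvection as the commutator of
two such pushes, and deduce tameness. This part uses a complex modelled on
Putman's complex of vanishing subsurfaces~\cite{pu}.

Section~\ref{basic} collects facts on surfaces, and
Section~\ref{preliminary} contains the topological tools. The three parts
of the proof occupy Sections~\ref{criterion}, \ref{abelian} and
\ref{proofthm}. The connectivity of the complexes is proved in
Appendix~\ref{appendix}.

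\section{Basics on the action on homology}\label{basic}

Let $S=N_g^b$ with $g\geq3$. Let $V(S)\cong\Z^{g-1}$ be the first homology,
modulo torsion, of the closed surface obtained by capping $\partial S$ with
disks. We regard elements of $V(S)$ as columns and elements of $V(S)^*$ as
rows. Let $\rho:\M(S)\to GL(V(S))$ be the action, and put
$\J(S)=\ker\rho$. Then $\I(N_g)$ has finite index in $\J(N_g)$. We use the
following known facts.
\begin{itemize}
\item[(F1)] The image of $\rho$ contains every automorphism congruent to
the identity modulo $2$ (\cite{mp,gp}; see \cite[Section~3.2]{hk}).
\item[(F2)] The group $\M(S)$ and the finite index subgroups of $SL(n;\Z)$
are of type $F_k$ for all $k$ (\cite{iv,bs}).
\item[(F3)] If $\bar S$ is obtained by capping some boundary components,
then $\M(S)\to\M(\bar S)$ is onto and its kernel has a finite classifying
space. This is the Birman exact sequence: for one component, the kernel is
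the fundamental group of the unit tangent bundle of the orientation cover
of $\bar S$.
\end{itemize}
The kernel in (F3) lies in $\J(S)$. Hence whether $\J(N_g^b)$ is of type
$F_k$ does not depend on $b$ (see \cite[Section~7.2]{ge}).

An oriented two-sided simple closed curve $\delta$ with an oriented
neighborhood has a class $v_\delta\in V(S)$ and an algebraic intersection
functional $\phi_\delta\in V(S)^*$. We choose signs so that the Dehn twist
satisfies $\rho(t_\delta)=1+v_\delta\phi_\delta$.

For the next definition, let $S$ be any compact connected surface, and let
$\Delta\subset\partial S$ be a non-empty finite union of disjoint open
intervals. Put $e(N_g^b)=g$ and $e(\Sigma_g^b)=2g$. A \emph{chain} is an
ordered pair $(\alpha,\beta)$ of two-sided simple closed curves meeting
transversely in one point. Its regular neighborhood is a one-holed torus.
A \emph{tether} is an embedded arc from $\beta$ to $\Delta$, otherwise
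disjoint from the chain. Following \cite{hv}, let $X(S,\Delta)$ be the
simplicial complex whose vertices are the isotopy classes of tethered
chains, and whose simplices are the systems that can be realized
disjointly.

Cutting $S$ along a $p$-simplex $\sigma$ gives a surface $S_\sigma$ with
the same number of boundary components and $e(S_\sigma)=e(S)-2p-2$. The
link of $\sigma$ is the complex of $S_\sigma$, with the subdivided
intervals. The stabilizer of $\sigma$ preserves the order of the tethers,
so it fixes $\sigma$ pointwise, and it equals $\M(S_\sigma)$. If $S$ is
non-orientable, then so is $S_\sigma$, and $V(S)$ is the direct sum of
$V(S_\sigma)$ and the homology groups of the $p+1$ tori. Hence
$\J(S)\cap\M(S_\sigma)=\J(S_\sigma)$.

For $S=N_g^1$, $v\in V(S)$ and $\phi\in V(S)^*$, put
$\mu_1(\delta)=\phi(v_\delta)$ and $\mu_2(\delta)=\phi_\delta(v)$. Both are
linear on the first homology of any oriented subsurface. For $r=0,1,2$, let
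$X_r(S,\Delta)$ be the full subcomplex of $X(S,\Delta)$ on the vertices for
which $\mu_1,\dots,\mu_r$ vanish on both curves. Thus $X_0=X$. We prove the
following in Appendix~\ref{appendix}.

\begin{prop}\label{conn}
Let $j\geq-1$.
\begin{enumerate}
\item If $e(S)\geq5j+8$, then $X(S,\Delta)$ is $j$-connected.
\item If $r\in\{1,2\}$ and $g\geq6j+9+2r$, then $X_r(N_g^1,\Delta)$ is
$j$-connected.
\end{enumerate}
\end{prop}

Finally, let $\partial$ be a boundary component of $S=N_g^b$. We call
$t_{\delta'}t_\delta^{-1}$ a \emph{BP map around $\partial$} if $\delta$
belongs to a chain and $\delta\cup\delta'\cup\partial$ is the boundary of a
connected oriented subsurface, whose orientation defines the twists. With
suitable orientations of the curves we have
$v_{\delta'}=v_\delta\neq0$ and $\phi_{\delta'}=\phi_\delta\neq0$, so this
element lies in $\J(S)$. If a chain $\xi$ is tethered to $\partial$, then a
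regular neighborhood of $\partial\cup\xi$ supports a BP map $z_\xi$ around
$\partial$ whose subsurface is a pair of pants. It commutes with
$\M(S_\xi)$, and it becomes trivial when $\partial$ is capped.

\section{Preliminaries}\label{preliminary}

\subsection{On small, movable and tame maps}\

All spaces are CW complexes, and $BG=EG/G$ is a classifying space of $G$.
A class $\chi\in H^1(Y;\R)$ is represented by a continuous function $h$ on
the universal cover with $h(\gamma y)=h(y)+\chi(\gamma)$. The \emph{drift}
of a path is the change of $h$ along a lift. For paths in a fixed finite
subcomplex, it is independent of $h$ up to a bounded error. A space mapping
to $Y$ is given the pulled back class.

A \emph{flow} of a map $K\to Y$, with $K$ finite, is a homotopy
$H:K\times[0,\infty)\to Y$ which starts at this map, stays in a finite
subcomplex, and is such that the path $H(x,[0,s])$ has drift $s+O(1)$,
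uniformly in $x$ and $s$. If $\chi$ is integral, let $\widetilde Y$ be the
associated $\Z$-cover. A \emph{lower half} is a subcomplex of
$\widetilde Y$ which lies over a finite subcomplex of $Y$ and on which $h$
is bounded above. We say that a map $f:Y_0\to Y$ is
\begin{itemize}
\item \emph{$k$-small} if $f|Y_0^{(k)}$ is homotopic to a map into a finite
subcomplex;
\item \emph{$k$-movable} if its restriction to each finite subcomplex of
$Y_0^{(k)}$ has a flow;
\item \emph{$k$-tame} if $\chi$ is integral and the lift
$\widetilde Y_0\to\widetilde Y$ is $k$-small on each lower half.
\end{itemize}
A space has one of these properties if its identity map does. By cellular
approximation, each property is invariant under homotopy and under
composition with other maps on either side. In particular, if a
$k$-connected map $Y_0\to Y$ has one of them, then so does $Y$. By the
homotopy extension property, an extension of a $k$-small map over finitely
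many cells is $k$-small.

A map into a finite complex can be compressed into the skeleton of the
dimension of its domain by pushing it off the higher cells one at a time.
Each step moves points within one closed cell. So the drift of this
homotopy is bounded by a constant depending only on the target. We call it
a \emph{controlled approximation}.

We need two examples.
\begin{itemize}
\item[(E1)] A connected space with $\chi\neq0$ is $0$-movable. A product
$Y\times S^1$ with $\chi\neq0$ on $S^1$ is $k$-movable for all $k$.
\item[(E2)] Let $\chi:G\to\Z$ be onto with kernel $J$, and let $Z=BJ$. Then
$BG$ is the mapping torus of a cellular map $f:Z\to Z$, which we choose so
that the suspension semiflow has positive drift. If $Z^{(j)}$ is finite,
this semiflow shows that the mapping torus of $f|Z^{(j)}$ is $k$-movable
for all $k$, and that $BG$ is $j$-movable.
\end{itemize}

\begin{lem}\label{glue}
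Let $Y_1=Y_0\cup_\varphi(B\times D^p)$, with $p\geq1$ and $\varphi$
cellular, and let $f:Y_1\to Y$ be a map. Suppose that $p>k$ or that $B$ is
$(k-p)$-movable. If $f|Y_0$ is $k$-movable (resp.\ $k$-tame), then so is
$f$.
\end{lem}

\begin{proof}
We may assume $p\leq k$. A finite subcomplex of $Y_1^{(k)}$ lies in
$K_0\cup(B_0\times D^p)$, with $K_0\subset Y_0^{(k)}$ and
$B_0\subset B^{(k-p)}$ finite. Take a flow $F$ of $B_0$ in $B$. By
controlled approximation, we may assume that it stays in a finite
subcomplex $B_1$ of dimension at most $k-p+1$. Enlarge $K_0$ to contain
$\varphi(B_1\times S^{p-1})$.

In the movable case, take a flow $H$ of $f|K_0$. For $x\in B_0$ and
$u\in S^{p-1}$, extend it by
$$
H((x,\lambda u),s)=
\begin{cases}
f(F(x,s),2\lambda u)&(0\leq\lambda\leq\frac12),\\
H\bigl(\varphi(F(x,(2-2\lambda)s),u),(2\lambda-1)s\bigr)
&(\frac12\leq\lambda\leq1).
\end{cases}
$$
This is a flow.

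In the tame case, let $P$ be a lower half of $\widetilde B_0$. Move each
$x\in P$ along $F$ for the time $\max(0,-h(x))$. This homotopy stays in a
lower half of $\widetilde B$ and ends in a finite subcomplex $B_2$. Apply it
on the inner half of $D^p$, and use its tracks in
$\widetilde B\times S^{p-1}$ on the outer collar. We see that each lower
half of $\widetilde Y_1^{(k)}$ can be homotoped into
$P_0\cup(B_2\times D^p)$, for some such $B_2$ and some lower half $P_0$ of
$\widetilde Y_0$. This complex has finitely many cells outside $P_0$, so
the lift of $f$ is $k$-small on it.
\end{proof}

We mostly apply Lemma~\ref{glue} to Borel constructions
$X_G=(EG\times X)/G$, where $G$ acts on $X$ and the stabilizer $G_\sigma$
of each cell $\sigma$ fixes it pointwise. Adding the orbit of a $p$-cell
$\sigma$ to $X$ attaches $BG_\sigma\times D^p$ to $X_G$. Since movability
and tameness are tested over finite subcomplexes, infinitely many
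attachments are allowed.

\subsection{On abelian covers of finite complexes}\

The next lemma is a form of the Bieri--Renz theorem (cf.\ \cite{br,fgs}).

\begin{lem}\label{cover}
Let $Y$ be a finite complex with a class $q\in H^1(Y;\Z^d)$, and let
$\widetilde Y$ be the associated $\Z^d$-cover. The set of unit vectors
$\chi\in\R^d$ such that $Y$ is $k$-movable for $\la\chi,q\ra$ is open. If it
is the whole sphere, then $\widetilde Y$ is $k$-small.
\end{lem}

\begin{proof}
Let $h:\widetilde Y\to\R^d$ be equivariant, and put
$P=\widetilde Y^{(k)}$. Stop a flow for $\chi$ at a large time and take a
controlled approximation. We get an equivariant map $\varphi:P\to P$,
equivariantly homotopic in $\widetilde Y$ to the inclusion, with
$\la\chi,h\varphi(x)-h(x)\ra>1$ for all $x$. This inequality is an open
condition on $\chi$. Conversely, suppose that it holds, and iterate the
homotopy. The drift of $x$ at integer times, interpolated linearly, is a
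homeomorphism of $[0,\infty)$ depending continuously on $x$.
Reparametrizing by its inverse gives a flow. This proves openness.

Now suppose that all $\chi$ occur. We get a finite open cover $\{O_i\}$ of
the sphere, iterated homotopies $H^i_s:P\to\widetilde Y$ for $s\geq0$, and a
constant $c$ such that
$$
|hH^i_s(x)-h(x)|\leq c(s+1),\qquad
\la\chi,hH^i_s(x)-h(x)\ra\geq s-c\quad(\chi\in O_i).
$$
Take a partition of unity $\{\lambda_i\}$ subordinate to the cover and a
large number $T$, and put
$$
s_i(x)=T\min(1,|h(x)|)\,\lambda_i(-h(x)/|h(x)|),
$$
with $s_i(x)=0$ if $h(x)=0$. Move $x$ along $H^1$ for the time $s_1(x)$,
return to $P$ by a controlled approximation, move the result along $H^2$
for the time $s_2(x)$, and so on. This is a homotopy of bounded
displacement from the inclusion to a map $\Phi:P\to P$. If $|h(x)|\geq1$,
the component of $h\Phi(x)-h(x)$ in the direction $-h(x)$ is at least
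$T-c'$, with $c'$ independent of $T$. Fix $T\geq c'+2$. Since the
displacement is bounded, there is $c''$ with
$$
|h\Phi(x)|\leq\max(|h(x)|-1,\,c'')\qquad(x\in P).
$$
Iterate this homotopy, and stop the point $x$ at the time $|h(x)|$. On the
resulting image $h$ is bounded, so the image lies in a finite subcomplex.
\end{proof}

\subsection{On the obstruction to type $F_k$}\label{obstruction}\

Let $k\geq1$, and let $J$ be of type $F_{k-1}$; every group is of type
$F_0$. Choose $Z=BJ$ with one vertex and with $A=Z^{(k-1)}$ finite. Put
$\Omega=\pi_k(Z,A)$. This is $J$ if $k=1$, the relation subgroup of the free
group $\pi_1(A)$ if $k=2$, and a $J$-module if $k\geq3$.

Let $\LL$ be the lattice of $\pi_1(A)$-invariant subgroups of $\Omega$,
with order $\leq$ and join $\vee$. An element of $\LL$ is \emph{compact} if
it is generated by finitely many $\pi_1(A)$-orbits. A subset of $\LL$ is
\emph{bounded} if it has a compact upper bound. For a finite subcomplex
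$K\supset A$, the image $\Omega_K$ of $\pi_k(K,A)$ is compact, and each
compact element lies in some $\Omega_K$. If $\Omega=\Omega_K$, then $K\to Z$
is $k$-connected. So $J$ is of type $F_k$ if $\Omega$ is compact.

\begin{lem}\label{small}
\begin{enumerate}
\item If $A$ is a subcomplex of $P$ and $f:P\to Z$ is a $k$-small map
extending the inclusion of $A$, then $f_*\pi_k(P,A)$ lies in a compact
element.
\item A group whose classifying space is $k$-small is of type $F_k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Homotope $f|P^{(k)}$ into a finite subcomplex $K$, and enlarge $K$ to
contain the track of $A$. By homotopy extension, $f|P^{(k)}$ is then
homotopic into $K$ relative to $A$. So the image lies in $\Omega_K$.

(2) This follows by induction on $k$, applying (1) to the identity of $Z$.
\end{proof}

A cellular map $f:Z\to Z$ induces an endomorphism of $\Omega$. It also
induces a map $f_*:\LL\to\LL$, sending $x$ to the element generated by
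$f(x)$. This is functorial, and $f_*$ preserves joins and compact elements.
For two maps $T,T'$ with these properties, write $T\sim_ET'$ if
$$
T(x)\vee E=T'(x)\vee E\quad\text{for all }x,
$$
and write $T\sim T'$ if this holds for some compact $E$. For fixed $E$, the
relation $\sim_E$ is an equivalence relation, and
\begin{equation}\label{error}
T\sim_ET'\quad\text{implies}\quad UTU'\sim_{U(E)}UT'U'.
\end{equation}

If $f$ and $f'$ are freely homotopic, then $f_*\sim f'_*$. Indeed, take a
cellular homotopy and a finite $K\supset A$ containing the track of $A$,
and put $E=\Omega_K$. If $k=1$, the two homomorphisms differ by conjugation
by an element of $E$. If $k\geq2$, the exact sequence of the triple
$(Z,K,A)$ gives
\begin{equation}\label{track}
f(\omega)\equiv w\cdot f'(\omega)\pmod E\qquad(\omega\in\Omega),
\end{equation}
where $w\in\pi_1(A)$ is the track of the vertex.

\section{A finiteness criterion in terms of transvections}\label{criterion}

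Let $n\geq4$, and let $\Gamma$ be the kernel of
$SL(n;\Z)\to SL(n;\Z/2\Z)$. The aim of this section is the following
criterion.

\begin{prop}\label{crit}
Let $\rho:M\to\Gamma$ be an epimorphism with kernel $J$, where $M$ is of
type $F_k$ and $J$ is of type $F_{k-1}$. Suppose that, for each
$\tau=1+2v\phi\neq1$ with $v$ an integral column, $\phi$ an integral row and
$\phi v=0$, the classifying space of $\rho^{-1}\la\tau\ra$ is $k$-tame for
both epimorphisms onto $\Z$ with kernel $J$. Then $J$ is of type $F_k$.
\end{prop}

We use the notation of Subsection~\ref{obstruction}. For $m\in M$, choose a
cellular map $f_m:Z\to Z$ inducing conjugation by $m$. We say that
$T:\LL\to\LL$ is \emph{locally bounded} if $\{T^ix\mid i\geq0\}$ is bounded
for each compact $x$. This depends only on the $\sim$-class of $T$, since
$T'\sim_ET$ gives $T'^ix\leq\bigvee_{j\leq i}T^j(x\vee E)$.

\begin{lem}\label{bounded}
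If $\rho(m)=\tau$ is as in Proposition~\ref{crit}, then $(f_m)_*$ is
locally bounded.
\end{lem}

\begin{proof}
The $\Z$-cover of the mapping torus of $f=f_m$ is the two-sided mapping
telescope. It retracts onto the copy of $Z$ at level $0$, by a map which
follows the semiflow on the negative levels. Let $K\supset A$ be finite. Let
$P$ be the union of the telescope of $f|A$ up to level $0$ and the copies
of $K$ at the levels $0,-1,-2,\dots$. This is a lower half, so $P\to Z$ is
$k$-small. Place $\omega\in\pi_k(K,A)$ at level $-i$ and slide its boundary
up to level $0$. We get an element of $\pi_k(P,A)$ which maps to
$f^i(\omega)$. Now apply Lemma~\ref{small}~(1).
\end{proof}

Fix a finite symmetric generating set $M_0$ of $M$ which, if $k\geq2$,
contains the elements of $J$ given by the edges of $A$. The next lemma is a
relative of the 1-2-3 theorem \cite{bbms} and of its higher-dimensional
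version \cite{cs}.

\begin{lem}\label{generate}
There is a compact $x\in\LL$ such that $\Omega$ is the only element of $\LL$
which contains $x$ and is mapped into itself by $f_m$ for all $m\in M_0$.
\end{lem}

\begin{proof}
For each compact $x$, take the smallest element $L\geq x$ that is mapped
into itself by these maps. These elements $L$ form a directed family with
union $\Omega$, and we must show that $\Omega$ belongs to it. If $k=1$, this
says that $J$ is the normal closure in $M$ of a finite set, which holds
because $\Gamma$ is finitely presented.

Let $k\geq2$. Then $M$ has a finite monoid presentation on $M_0$, and each
relation gives a based homotopy between two composites of the $f_m$. By
\eqref{track}, the $f_m$ define an action of $M$ on $\Omega/L$ for all
sufficiently large $L$. If $m\in J$ is given by an edge $w$, then $f_m$ is
homotopic to the identity with track $w$. So, for large $L$, the action of
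$\pi_1(A)$ on $\Omega/L$ factors through $J$ and is the restriction of the
action of $M$. When $k=2$, this implies that $\Omega/L$ is abelian. Thus the
groups $\Omega/L$ form a directed system of $M$-modules with direct limit
$0$.

By the Hurewicz theorem, the quotient map defines a class
$$
\kappa_L\in H^k(Z,A;\Omega/L)=\Hom_{\pi_1(A)}(\Omega,\Omega/L).
$$
By naturality under the $f_m$, its image in $H^k(J;\Omega/L)$ is
$\Gamma$-invariant. The finiteness properties of $J$, $\Gamma$ and $M$ give
$$
\varinjlim H^p(\Gamma;H^j(J;\Omega/L))=0\quad(j<k),\qquad
\varinjlim H^k(M;\Omega/L)=0,
$$
since the relevant cochain groups are finite sums of the coefficients. The
Lyndon--Hochschild--Serre spectral sequence then gives
$\varinjlim H^k(J;\Omega/L)^\Gamma=0$. Also
$\varinjlim H^{k-1}(A;\Omega/L)=0$. By the exact sequence of $(Z,A)$, we
have $\kappa_L=0$ for some $L$, that is, $L=\Omega$.
\end{proof}

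We need two results on linear groups. Let $e_{ij}\in SL(n;\Z)$ be the
elementary matrices.
\begin{itemize}
\item (Carter--Keller \cite{ck}) There is $l$ such that each element of
$SL(n;\Z)$ is a product of $l$ powers of the $e_{ij}$.
\item (van der Kallen \cite{vdk}) Let $\Lambda$ be a commutative ring and
$n\geq4$. For each unimodular column $v$ and each row $\phi$ with
$\phi v=0$, the Steinberg group $St_n(\Lambda)$ contains a lift
$X(v,\phi)$ of $1+v\phi$. These lifts are natural in $\Lambda$ and satisfy
$sX(v,\phi)s^{-1}=X(sv,\phi s^{-1})$ for $s\in St_n(\Lambda)$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{crit}]
\emph{Step 1. Passing to $SL(n;\Z)$.}
For $\gamma\in\Gamma$, put $U_\gamma=(f_m)_*$ for some lift $m$. Maps given
by two lifts are freely homotopic, so
$U_\gamma U_{\gamma'}\sim U_{\gamma\gamma'}$ and $U_1\sim\mathrm{id}$. Let
$c_1,\dots,c_d$ represent the cosets of $\Gamma$ in $SL(n;\Z)$. We work in
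$\LL^d$, where all notions are defined coordinatewise. Call the
$e_{ij}^{\pm1}$ \emph{letters}. For a letter $s$, define
$T_s:\LL^d\to\LL^d$ by sending the $i$-th coordinate to the $j$-th by
$U_\gamma$, where $sc_i=c_j\gamma$. For a word $w$ in the letters, let $T_w$
be the composite. We have the following.
\begin{enumerate}
\item[(a)] If $w$ and $w'$ represent the same matrix, then $T_w\sim T_{w'}$.
\item[(b)] Each $T_s$ is locally bounded.
\item[(c)] For some compact $x$, the join of all $T_wx$ is
$(\Omega,\dots,\Omega)$.
\end{enumerate}
Here (a) is immediate. For (b), the map $T_s^2$ acts on the $i$-th
coordinate by a map equivalent to $U_{c_i^{-1}s^2c_i}$, so
Lemma~\ref{bounded} applies to it. For (c), choose words representing
$c_i\rho(m)c_i^{-1}$ for all $i$ and all $m\in M_0$. Such a word acts on the
$i$-th coordinate as $(f_m)_*$, up to a compact error. It suffices to take
$x$ so that each coordinate contains these finitely many errors and the
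element of Lemma~\ref{generate}.

\emph{Step 2. Uniform control of the errors.}
The \emph{syllable length} of a word is the least number of powers of
letters whose concatenation is that word. By (b), if $E$ is compact and $w$
ranges over words of bounded syllable length, then the elements $T_wE$ form
a bounded set.

Let $\mathcal P$ be the set of pairs $p=(v,\phi)$ over $\Z$ with $v$
primitive and $\phi v=0$. Consider families of words
$(w_p)_{p\in\mathcal P}$ of bounded syllable length. Identify two families
if there is one compact $E$ with $T_{w_p}\sim_ET_{w'_p}$ for all $p$. By
\eqref{error} and the previous paragraph, the classes form a monoid
$\mathcal W$ under concatenation.

A \emph{move} replaces a subword of length at most $3$ by a word of length
at most $3$ representing the same matrix. There are finitely many such
replacements, so by (a) they have a common compact error $E_0$. A move made
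after a prefix $w$ has error $T_wE_0$. Hence two families are identified
whenever each $w_p$ can be changed into $w'_p$ by moves through words of
uniformly bounded syllable length. The number of moves need not be bounded.

Let $\Lambda=\Z^{\mathcal P}$ be the product ring. It follows that
$x_{ij}(a)\mapsto(e_{ij}^{a_p})_p$ defines a homomorphism
$St_n(\Lambda)\to\mathcal W$. Indeed, the additivity relations follow by
cancellation, and the commutation relations by moving one letter at a time.
For the remaining Steinberg relation, take letters $s=e_{ij}^{\pm1}$ and
$t=e_{jm}^{\pm1}$ with $i\neq m$, so that $st=tsu$ for a letter $u$
commuting with both. We pass from $s^at^b$ to $t^bs^au^{ab}$ by moving one
$s$ at a time across $t^b$, and carrying each new $u$ to the right end as
soon as it appears. The syllable length stays bounded.

The tautological pair $(\mathbf v,\boldsymbol\phi)$ over $\Lambda$, whose
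$p$-th component is $p$, has $\mathbf v$ unimodular. Write
$X(\mathbf v,\boldsymbol\phi)$ as a product of Steinberg generators. This
gives a family $(u_p)$ of bounded syllable length in which $u_{(v,\phi)}$
represents $1+v\phi$. A letter $s$ permutes $\mathcal P$ by
$s(v,\phi)=(sv,\phi s^{-1})$, and so induces an automorphism of $\Lambda$.
By naturality, $(u_{sp})_p$ is the image of
$X(s\mathbf v,\boldsymbol\phi s^{-1})$. Therefore van der Kallen's relation
gives one compact $E$ such that
\begin{equation}\label{conj}
T_{u_{sp}}T_s\sim_ET_sT_{u_p}
\quad\text{for all letters $s$ and all $p\in\mathcal P$.}
\end{equation}

\emph{Step 3. Shortening words.}
With $x$ as in (c), let $x_r$ be the join of the $T_wx$ over the words of
length at most $r$. Each $x_r$ is compact, and by (c) each compact element
lies below some $x_r$. Choose $c$ with $E\leq x_c$ and $T_{u_p}x\leq x_c$ for
all $p$. Since $x_{r+1}=x\vee\bigvee_sT_sx_r$, induction on $r$ using
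\eqref{conj} gives
$$
T_{u_p}x_r\leq x_{r+c}\quad\text{for all $p$ and $r$.}
$$
By the theorem of Carter and Keller, each word $w$ of length $lc+1$
satisfies $T_w\sim T_{u_{p_1}}\cdots T_{u_{p_l}}$ for some
$p_1,\dots,p_l$. There are finitely many such words, so we can choose $r$
with all these errors below $x_r$. Then $T_wx_r\leq x_{r+lc}$ for all such
$w$, and hence $x_{r+lc+1}=x_{r+lc}$. This compact element is mapped into
itself by every $T_s$, so it equals $(\Omega,\dots,\Omega)$ by (c). Thus
$\Omega$ is compact.
\end{proof}

\section{Kernels of abelian quotients of $\J(S)$}\label{abelian}

We first treat characters in general position.

\begin{lem}\label{generic}
Let $k\geq0$ and $g\geq5k+3$, and let $\partial$ be a boundary component of
$S=N_g^b$. If a homomorphism $\chi:\J(S)\to\R$ is non-zero on every BP map
around $\partial$, then $B\J(S)$ is $k$-movable.
\end{lem}

\begin{proof}
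We use induction on $k$. The case $k=0$ is (E1). Let $k\geq1$, and let
$G=\J(S)$ act on $X=X(S,\Delta)$, where $\Delta$ is an interval in
$\partial$. This complex is $(k-1)$-connected by
Proposition~\ref{conn}~(1).

The stabilizer $G_\xi$ of a vertex commutes with $z_\xi$. So $BG_\xi\to BG$
factors through $BG_\xi\times S^1$, and is $k$-movable by (E1). Let $\sigma$
be a $p$-simplex with $1\leq p\leq k$. Then $G_\sigma=\J(S_\sigma)$, and
$S_\sigma$ has genus $g-2p-2\geq5(k-p)+3$. The new boundary component of
$S_\sigma$ cobounds an orientable surface with $\partial$, so a BP map
around it is a BP map around $\partial$ in $S$. By induction, $BG_\sigma$ is
$(k-p)$-movable. By Lemma~\ref{glue}, the $k$-connected map $X_G\to BG$ is
$k$-movable.
\end{proof}

Now let $S=N_g^b$, $V=V(S)$ and $G=\J(S)$. Cap the boundary components
$\partial_1,\dots,\partial_m$ to get $\bar S$. Put $\bar G=\J(\bar S)$ and
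$\Pi=\ker(G\to\bar G)$. Let $Q$ be an $SL(V)$-invariant lattice in a real
algebraic representation $W=W_1\oplus\dots\oplus W_m$ of $SL(V\otimes\R)$.
We call a homomorphism $q:G\to Q$ \emph{admissible} if
\begin{itemize}
\item it is equivariant for conjugation by $\rho^{-1}(SL(V))$, and
\item for each $i$ and each BP map $z$ around $\partial_i$, the
subrepresentation generated by $q(z)$ is $W_i$.
\end{itemize}
The group $\rho(\M(S))\cap SL(V)$ is Zariski dense by (F1), and the normal
subgroup $\Pi$ contains a BP map around each $\partial_i$. Hence $q(\Pi)$
spans $W$, and so has finite index in $Q$. For a subcomplex $C$ of a
classifying space, we write $\widehat C$ for its full preimage in the
universal cover.

\begin{prop}\label{push}
Let $k\geq1$ and $g\geq5k+3$, let $q$ be admissible, and suppose that
$B\bar G$ has finite $(k-1)$-skeleton $A$. Then
$\widehat C_{\ker q}\to B(\ker q)$ is $k$-small for each finite subcomplex
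$C\subset B\bar G$.
\end{prop}

\begin{proof}
We may assume $C\supset A$. By (F3), $\widehat C_G$ is homotopy equivalent to
a finite complex. The union of these spaces is $(E\bar G)_G\simeq BG$. In
the sphere of rays of $W^*$, let $O_C$ (resp.\ $O$) be the set of $\chi$
for which $\widehat C_G$ (resp.\ $BG$) is $k$-movable with respect to
$\chi q$. By Lemma~\ref{cover}, each $O_C$ is open.

Every $\chi$ is non-zero on $q(\Pi)$, so $B\Pi$ is $0$-movable. The cells of
$B\bar G$ outside $A$ have dimension at least $k$. So Lemma~\ref{glue} shows
that $O_C\subset O_{C'}\subset O$ for $C\subset C'$. Conversely, let
$\chi\in O$. Since $\widehat A_G$ is homotopy finite and a flow stays in a
finite subcomplex, $\widehat A_G\to\widehat C_G$ is $k$-movable for some $C$.
Then $\chi\in O_C$, again by Lemma~\ref{glue}. Thus $O=\bigcup O_C$ is open.

Suppose that $O$ is not the whole sphere. Its complement is compact and
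invariant under $\rho(\M(S))\cap SL(V)$, so it contains a minimal non-empty
closed invariant set $F$. Take $\chi_0\in F$, and $i$ with
$\chi_0|W_i\neq0$. By Lemma~\ref{generic}, $F$ is covered by the countably
many hyperplanes $q(z)^\perp$, where $z$ is a BP map around $\partial_i$. By
Baire's theorem, one of them contains a non-empty open subset of $F$. By
minimality and compactness, finitely many translates of this hyperplane
cover $F$. Zariski density and the irreducibility of $SL(V\otimes\R)$ now
show that the whole $SL(V\otimes\R)$-orbit of $\chi_0$ lies in one of these
translates. So $\chi_0$ vanishes on the subrepresentation generated by
$q(z)$, which is $W_i$. This is a contradiction.

By compactness, $O_C$ is the whole sphere for all large $C$. For such $C$,
Lemma~\ref{cover} shows that the $Q$-cover of $\widehat C_G$ is $k$-small.
This cover is a disjoint union of copies of $\widehat C_{\ker q}$. The claim
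for smaller $C$ follows by restriction.
\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{proofthm}

We first prove, by induction on $k$, that $\J(N_g^1)$ is of type $F_k$ for
$g\geq6k+7$. There is nothing to prove for $k=0$. So let $k\geq1$, assume
the assertion for smaller values, and put $S=N_g^1$ with $g\geq6k+7$.

Let $\tau=1+2v\phi$, where $v\in V(S)$ and $\phi\in V(S)^*$ are non-zero and
$\phi v=0$. Put $G=\rho^{-1}\la\tau\ra$, and let $\chi:G\to\Z$ be either
epimorphism with kernel $\J(S)$. Since $G$ fixes $v$ and $\phi$, it acts on
$X_2=X_2(S,\Delta)$, where $\Delta$ is one interval. For a simplex $\sigma$
of $X_2$ of dimension at most $k$, we have $v\in V(S_\sigma)$ and
$\phi\in V(S_\sigma)^*$. Hence, by (F1), $\chi:G_\sigma\to\Z$ is onto with
kernel $\J(S_\sigma)$.

\begin{lem}\label{vertex}
For each vertex $\xi$ of $X_2$, the map $BG_\xi\to BG$ is $k$-tame.
\end{lem}

\begin{proof}
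Let $(\alpha,\beta)$ be the chain of $\xi$, and regard $R=S_\xi$ as a
subsurface disjoint from it. By induction, we can choose $B\J(R)$ with
finite $(k-1)$-skeleton $A$. Realize $BG_\xi$ as a mapping torus as in (E2),
and let $\T\subset BG_\xi$ be the mapping torus of the restriction to $A$.
Then $\T$ is movable in all degrees, and the cells outside $\T$ have
dimension at least $k$.

\emph{Step 1. Pushing one curve.}
Let $R_\alpha\cong N_{g-2}^2$ be a regular neighborhood of the union of $R$,
$\alpha$ and an arc joining them. It is obtained from $S$ by cutting along
an arc, so $\M(R_\alpha)\subset\M(S)$. One of its boundary components is
parallel to $\alpha$. Capping this component gives a retraction
$r_\alpha:\M(R_\alpha)\to\M(R)$, with kernel $\Pi_\alpha\ni t_\alpha$.

The group $\M(R_\alpha)$ fixes $v_\alpha$ and $\phi_\alpha$, and it acts on
$\ker\phi_\alpha/\Z v_\alpha=V(R)$ through $r_\alpha$. So each
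$f\in\J(R_\alpha)$ acts on $V(S)$ as
$$
1+v'\phi_\alpha+v_\alpha\phi'+c\,v_\alpha\phi_\alpha
\qquad(v'\in V(R),\ \phi'\in V(R)^*,\ c\in\Z),
$$
and $q(f)=(v',\phi')$ defines an equivariant homomorphism
$$
q:\J(R_\alpha)\to V(R)\oplus V(R)^*.
$$
Let $z=t_{\delta'}t_\delta^{-1}$ be a BP map around the component parallel
to $\alpha$. In $S$ we have $v_{\delta'}=v_\delta\pm v_\alpha$ and
$\phi_{\delta'}=\phi_\delta\pm\phi_\alpha$. Hence $q(z)$ is the image of
$(\pm v_\delta,\pm\phi_\delta)$, and both of its entries are non-zero. Since
$V(R)\otimes\R$ and its dual are irreducible and not isomorphic, $q$ is
admissible.

Put $J_\alpha=\M(R_\alpha)\cap\J(S)$ and $G_\alpha=\M(R_\alpha)\cap G$. Then
$\ker q=J_\alpha\times\la t_\alpha\ra$, so $J_\alpha$ is a retract of
$\ker q$. By Proposition~\ref{push}, the map
$\widehat A_{J_\alpha}\to BJ_\alpha$ is $k$-small, where
$\widehat A\subset E\J(R)$.

The retraction $r_\alpha$ maps $G_\alpha$ onto $G_\xi$ and preserves $\chi$.
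Through it, $G_\alpha$ acts on $\widehat\T\subset EG_\xi$. The $\Z$-cover of
$\widehat\T_{G_\alpha}$ is $\widehat\T_{J_\alpha}$. The part of this cover
at or below an integer level deformation retracts, along the semiflow, onto
a translate of $\widehat A_{J_\alpha}$. Therefore
\begin{equation}\label{onecurve}
\widehat\T_{G_\alpha}\to BG_\alpha\quad\text{is $k$-tame.}
\end{equation}
All of this holds for $\beta$ as well.

\emph{Step 2. A commutator.}
The images of $\Pi_\alpha$ and $\Pi_\beta$ in $V(R)\oplus V(R)^*$ have
finite index. After correcting by powers of $t_\alpha$ and $t_\beta$, we
find an even $m>0$ and elements $a_1\in\Pi_\alpha$ and $a_2\in\Pi_\beta$ with
$$
\rho(a_1)=1+mv\phi_\alpha,\qquad\rho(a_2)=1+mv_\beta\phi.
$$
Both matrices commute with $\tau$. So $a_1$ and $a_2$ normalize $G$ and
preserve $\chi$. Moreover, $a_1$ normalizes $G_\alpha$ and $a_2$ normalizes
$G_\beta$. Put $a_3=a_1^{-1}$, $a_4=a_2^{-1}$, $g_0=1$ and
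$g_i=a_1\cdots a_i$. Since $\phi_\alpha(v_\beta)=\pm1$, we have
$\rho(g_4)=1\pm m^2v\phi$. Thus $g_4\in G$ and $\chi(g_4)\neq0$.

Let $H_1,H_2,H_3,H_4$ be copies of $G_\alpha,G_\beta,G_\alpha,G_\beta$. For
$y\in G_\xi$, let $y_i$ and $y_i'$ be the copies of $y$ and $a_iya_i^{-1}$ in
$H_i$. Define
$$
\G=\bigl\la H_1,\dots,H_4,u\bigm|
y_i'=y_{i+1}\ (i=1,2,3),\ \ y_4'=uy_1u^{-1}\ \ (y\in G_\xi)\bigr\ra.
$$
This is the fundamental group of a cycle of four groups with edge groups
$G_\xi$. There is a homomorphism $\psi:\G\to G$ which is conjugation by
$g_{i-1}$ on $H_i$ and sends $u$ to $g_4$. There is also an epimorphism
$r:\G\to G_\xi$ which is $r_\alpha$ or $r_\beta$ on each $H_i$ and sends $u$
to $1$. We give $\G$ the character $\chi\psi$, and let it act on $EG_\xi$
through $r$.

Take the product of $\widehat\T$ with the Bass--Serre tree of $\G$. This
shows that $\widehat\T_\G$ is obtained, up to homotopy, from the four spaces
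$\widehat\T_{H_i}$ by attaching four copies of $\T\times D^1$. By
\eqref{onecurve} and Lemma~\ref{glue}, the map $\widehat\T_\G\to BG$ induced
by $\psi$ is $k$-tame.

Next, $(EG_\xi)_\G\simeq B\G$ is obtained from $\widehat\T_\G$ by attaching
copies of $B(\ker r)\times D^p$ with $p\geq k$. The space $B(\ker r)$ is
$0$-movable, because $u\in\ker r$ and $\chi\psi(u)\neq0$. By
Lemma~\ref{glue}, $B\G\to BG$ is $k$-tame. Finally, the inclusion
$G_\xi\to G$ factors through $\psi$, by $y\mapsto y_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $\sigma$ be a $p$-simplex of $X_2$ with $1\leq p\leq k$. The genus of
$S_\sigma$ is $g-2p-2\geq6(k-p)+7$. By induction $\J(S_\sigma)$ is of type
$F_{k-p}$, so $BG_\sigma$ is $(k-p)$-movable by (E2). By
Lemmas~\ref{vertex} and \ref{glue}, the map $(X_2)_G\to BG$ is $k$-tame. It
is $k$-connected, since $X_2$ is $(k-1)$-connected by
Proposition~\ref{conn}~(2). Hence $BG$ is $k$-tame.

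This holds for each $\tau$ and both signs of $\chi$. By (F1), (F2) and the
induction hypothesis, Proposition~\ref{crit} applies to
$M=\rho^{-1}(\Gamma)$ with $n=g-1$. So $\J(N_g^1)$ is of type $F_k$, and the
induction is complete. By Section~\ref{basic}, the groups $\J(N_g)$ and
$\I(N_g)$ are of type $F_k$. This proves the theorem for $b=0$.

Now let $S=N_g^b$ with $b\geq1$, and let $D$ be the kernel of
$H_1(S;\Z)\to V(S)$. It is free abelian, and the boundary classes
$[\partial_i]$ form a basis of $D\otimes\R$. So $\M(S)$ acts trivially on
$D$. The formula $q(f)=f_*-1$ defines an equivariant homomorphism
$q:\J(S)\to\Hom(V(S),D)$ with kernel $\I(S)$. It sends a BP map
$t_{\delta'}t_\delta^{-1}$ around $\partial_i$ to
$\pm[\partial_i]\phi_\delta$. Hence $q$ is admissible, with $\bar S=N_g$ and
$W_i=\R[\partial_i]\otimes V(S)^*$. Apply Proposition~\ref{push} to the
finite $k$-skeleton $C$ of $B\J(N_g)$. The $k$-connected map
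$\widehat C_{\I(S)}\to B\I(S)$ is then $k$-small. By Lemma~\ref{small}~(2),
$\I(S)$ is of type $F_k$.
\end{proof}

\appendix
\section{}\label{appendix}

It remains to prove Proposition~\ref{conn}. We use two known results.
\begin{itemize}
\item (Hatcher--Vogtmann \cite[Proposition~5.5]{hv}) If $S$ is orientable of
genus $h$, then $X(S,\Delta)$ is $\lfloor(h-3)/2\rfloor$-connected.
\item (Wahl \cite[Lemma~2.5]{w}) Let $S$ be non-orientable, and let $\Delta$
lie in one boundary component. Call an arc with endpoints in $\Delta$
\emph{one-sided} if closing it up along the boundary gives a one-sided
curve. Then the complex of systems of disjoint, pairwise non-isotopic
one-sided arcs is contractible.
\end{itemize}
We call a map to a non-empty space \emph{$j$-null} if its restriction to the
$j$-skeleton is null-homotopic. Part (1) of the next lemma is a case of
\cite[Proposition~2.1]{hv}.

\begin{lem}\label{link}
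Let $X$ be a full subcomplex of $X'$, and let $j\geq0$. For a simplex
$\sigma$ of $X'$ with no vertex in $X$, let $X^\sigma$ be the intersection
of its link with $X$.
\begin{enumerate}
\item If each $X^\sigma$ is $(j-\dim\sigma-1)$-connected, then $(X',X)$ is
$j$-connected.
\item Suppose that $X'$ is $j$-connected, and that $X^\sigma$ is
$(j-\dim\sigma)$-connected whenever $\dim\sigma\geq1$. Then a map on $X$ is
$j$-null if it is $j$-null on $X^\xi$ for each vertex $\xi\notin X$.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $X'$ is built from $X$ by attaching the contractible complexes
$\sigma*X^\sigma$ along $\partial\sigma*X^\sigma$, in order of $\dim\sigma$.
In (1), each $\partial\sigma*X^\sigma$ is $(j-1)$-connected, and the claim
follows. In (2), we extend the map over the $(j+1)$-skeleton of $X'$. For a
vertex, this is possible by assumption. If $\dim\sigma\geq1$, it is possible
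because $\partial\sigma*X^\sigma$ is $j$-connected. Finally, $X^{(j)}$ is
null-homotopic in the $(j+1)$-skeleton of $X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conn}]
We treat (1) as the case $r=0$. Put $e_0(j)=5j+8$, and $e_r(j)=6j+9+2r$ for
$r=1,2$. We use induction on $r$, and for fixed $r$ induction on $e(S)$. For
$r>0$, a surface cut along tethered chains is given the components of $v$
and $\phi$ in the corresponding summands.

A homomorphism $H_1(\Sigma_h^1;\Z)\to\Z$ is a multiple of the intersection
number with a non-separating simple closed curve. So it vanishes on a
subsurface $\Sigma_{h-1}^1$. If $e(S)\geq e_r(-1)=2r+3$, then $S$ contains
$\Sigma_{r+1}^1$, and hence $X_r(S,\Delta)$ is non-empty. From now on let
$j\geq0$ and $e(S)\geq e_r(j)$.

\emph{Step 1. Reduction to one interval.}
Let $(S',\Delta')$ be a surface of the kind under consideration, with
$0\leq e(S)-e(S')\leq3$ if $r=0$, and $0\leq e(S)-e(S')\leq4$ if $r>0$. Let
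$\Delta_0$ be one interval of $\Delta'$. For a $p$-simplex $\sigma$ tethered
outside $\Delta_0$, we have $e(S'_\sigma)\geq e_r(j-p-1)$. By induction and
Lemma~\ref{link}~(1), the pair
$(X_r(S',\Delta'),X_r(S',\Delta_0))$ is $j$-connected. In particular, we may
assume that $\Delta$ is one interval.

We say that $(S',\Delta')$ has \emph{depth $i$} if it is obtained from
$(S,\Delta)$ by $i$ successive cuts. Here each cut is along a one-sided arc
if $r=0$, and along a vertex of $X_{r-1}$ if $r>0$. We allow $i\leq3$ in the
first case and $i\leq2$ in the second. The set $\Delta'$ always lies in one
boundary component. We show by descending induction on the depth that
$$
\iota:X_r(S',\Delta')\to X_r(S,\Delta)
$$
is $j$-null. Depth $0$ is the assertion of the proposition.

\emph{Step 2. Maximal depth.}
Let $\Delta_0$ be the first of the intervals into which $\Delta$ has been
cut. Let $F$ be a regular neighborhood of the union of the objects cut along
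and the segment of $\Delta$ spanned by their endpoints. If $r=0$, then
$F\cong N_3^1$. If $r>0$, then $F\cong\Sigma_2^1$, and
$\mu_1,\dots,\mu_{r-1}$ vanish on $F$. In both cases $F$ contains a vertex of
$X_r(S,\Delta)$, whose link contains $X_r(S',\Delta_0)$. By Step~1, $\iota$
is $j$-null.

\emph{Step 3. Smaller depth, for $r>0$.}
Here $e(S')\geq e_r(j)-2\geq e_{r-1}(j)$, so $X_{r-1}(S',\Delta')$ is
$j$-connected. For a $p$-simplex $\sigma$ of this complex with $p\geq1$, we
have
$$
e(S'_\sigma)\geq e_r(j)-2p-4\geq e_r(j-p).
$$
Cutting along a vertex increases the depth by one. So Lemma~\ref{link}~(2),
applied to $X_r(S',\Delta')\subset X_{r-1}(S',\Delta')$, shows that $\iota$
is $j$-null.

\emph{Step 4. Smaller depth, for $r=0$.}
Here $e(S')\geq5j+6$. If $S'$ is orientable, its genus is at least $2j+3$,
and $X(S',\Delta')$ is $j$-connected by the theorem of Hatcher and Vogtmann.

Otherwise, let $X'$ be the complex of disjoint systems of tethered chains
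and one-sided arcs in $(S',\Delta')$. By Wahl's theorem, the subcomplex of
arcs is contractible, and so is its intersection with the link of any system
of tethered chains. By Lemma~\ref{link}~(1), $X'$ is contractible.

Let $\sigma$ be a system of $p+1\geq2$ arcs, cutting $S'$ into pieces
$S_1,\dots,S_m$. Cut along the arcs one at a time. The first cut lowers $e$
by $1$, the $m-1$ separating cuts preserve the sum of the values of $e$, and
each other cut lowers it by at most $2$. Hence
$$
\sum_i(e(S_i)-2)\geq e(S')-2p-3\geq5j+3-2p>5(j-p+1).
$$
By induction, the complex of tethered chains of $S_i$ is
$(\lceil(e(S_i)-2)/5\rceil-2)$-connected. The complex
$X(S',\Delta')^\sigma$ is the join of these complexes, so it is
$(j-p)$-connected. Cutting along a single arc increases the depth by one. So
Lemma~\ref{link}~(2), applied to $X(S',\Delta')\subset X'$, shows that
$\iota$ is $j$-null.
\end{proof}

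\end{document}
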